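# The sharp range of unstable homotopy invariance for linear groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Homology is integral unless stated otherwise, and $k$ is an infinite field. Knudson proved that $H_q(E_2(R))\cong H_q(E_2(R[t]))$ for smooth $k$-algebras $R$, and asked what happens for $E_n$ with $n>2$. We determine, for every $n\ge3$, the exact degree in which homotopy invariance first fails.

**Previous results.** As far as I know, invariance for smooth $R$ was known in the following further cases.

* $n=\infty$ (Quillen).
* $R$ a field (Soulé; Knudson 1997).
* The $K_1$ statement for $n\ge3$ (Suslin 1977; Vorst 1981).
* $q=2$ and $n\ge5$ (Tulenbaev 1982; Lavrenov–Sinchuk–Voronetsky).
* The range of homological stability, roughly $n>q+\dim R$ (van der Kallen; Nesterenko–Suslin; Schlichting).

For $q\ge3$, no bound independent of $\dim R$ was known. Invariance fails for $H_1(SL_2)$ (Krstić–McCool) and for $H_2(E_3)$ (Wendt 2012). The group $SL_n(\mathbb Z[t])$ is not of type $FP_{n-1}$ (Bux–Mohammadi–Wortman 2010), and $H^2(SL_3(\mathbb Z[t]);\mathbb Q)$ is infinite dimensional (Cesa–Kelly).

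**Theorem A.** *Let $R$ be a smooth $k$-algebra of any dimension, let $n\ge3$, and let $G_n$ be $E_n$, $SL_n$ or $GL_n$. Then*
$$H_q(G_n(R))\longrightarrow H_q(G_n(R[t]))$$
*is an isomorphism for all $q\le n-2$.*

**Theorem B.** *Let $R$ be any Noetherian domain that is not a field, let $n\ge3$, and let $G_n$ be $E_n$ or $SL_n$. For $q=n-1$, the cokernel of this map has a free abelian direct summand of infinite rank.*

Here are some consequences.

* $H_q(SL_n(k[x_1,\dots,x_d]))=H_q(SL_n(k))$ for all $d$ and all $q\le n-2$. This fails for $q=n-1$ once $d\ge2$.
* $K_2(4,R[t])=K_2(4,R)$ for smooth $R$. Indeed $K_2(4,-)=H_2(E_4(-))$ on $k$-algebras (van der Kallen; van der Kallen–Stein).
* $H_{n-1}(SL_n(\mathbb Z[t]);\mathbb Q)$ is infinite dimensional for every $n\geq 3$.

By Popescu's theorem, Theorem A extends to regular rings containing an infinite perfect field. I make no claim about the Friedlander–Milnor conjecture, which partly motivated Knudson's question.

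The main new ingredient is Theorem 3.2. It says that the complex of frames in $k[x_1,\dots,x_d]^n$ is $(n-3)$-acyclic for every $d$.

**Results used.** Besides standard homological algebra, we use the following.

* **(F1)** (Quillen, Suslin.) Finitely generated projective modules over polynomial $k$-algebras are free. For $n\ge3$, $E_n$ is normal in $GL_n$ over any commutative ring, and $SL_n=E_n$ over polynomial rings over $k$ or $\mathbb Z$.
* **(F2)** (Vorst.) $GL_n(R[t])=E_n(R[t])\,GL_n(R)$ for smooth $R$ and $n\ge3$.
* **(F3)** (Quillen.) $E(R)\to E(R[t])$ is a homology isomorphism for regular $R$.
* **(F4)** Let $O$ be a local ring of a smooth $k$-variety and $h\in O$ a nonzero nonunit. There are a faithfully flat local inclusion $S=k[x_1,\dots,x_d]_{\mathfrak q}\subset O$ and $h'\in S$ with $O_{h'}=O_h$ and $S/h'=O/h'$. This is Gabber's presentation lemma (Colliot-Thélène–Hoobler–Kahn, *The Bloch–Ogus–Gabber theorem*, Theorem 3.1.1), applied to the reduced divisor of $h$.

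**Conventions.** Until §6, rings are commutative $k$-algebras. A *frame* in $B^n$ is a family of vectors that is linearly independent over every residue field of $B$. A space is *$d$-acyclic* if $\tilde H_j=0$ for $j\le d$. Generic choices are possible because finitely many proper closed subsets of an affine space, each defined over some extension of $k$, cannot contain all its $k$-points.

## 2. Moving configurations of frames

This section adapts Quillen's patching, Suslin's commutator method and the Lindel–Vorst reduction to whole configurations of frames.

Fix $n\ge3$ and a finite simplicial complex $Z$ with vertices $1,\dots,m$, whose simplices have at most $n-2$ vertices. For an $n\times m$ matrix $f$, write $f_x$ for a column and $f_\tau$ for the columns indexed by $\tau$. Put
$$Y(B)=\{f\in M_{n\times m}(B): f_\tau\text{ is a frame for all }\tau\in Z\}.$$

For a subspace $U\subset k^n$ of dimension 1 or 2, let $J_U(f)\subset B$ be the product over $\tau$ of the ideals of maximal minors of $f_\tau$ modulo $U$. It is generated by the values at $f$ of finitely many fixed polynomials, the *generators of $J_U$*, which depend only on $f$ modulo $U$. We have $J_{U'}\subset J_U$ if $U\subset U'$. We say $U$ is *transverse* at a prime $\mathfrak p$ if $J_U(f)\not\subset\mathfrak p$. Write $J_w$ and $J_{w,u}$ when $U$ is spanned by the indicated vectors.

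Let $0\ne w\in k^n$, $\eta\in B$ and $N\ge1$. An *$(N,\eta)$-move in direction $w$* is
$$f\longmapsto f+wa,\qquad a\text{ a row with entries in }(\eta J_w(f))^N.$$
A *move* is a $(1,1)$-move. It is *free* if $J_w(f)=B$.

Moves preserve $Y(B)$, since at each prime either $w$ is transverse or $f$ is unchanged. They are reversible, are preserved by ring maps, and lift along surjections of rings. For a word $\mathbf w=(w_1,\dots,w_\ell)$, a *$(\mathbf w,N,\eta)$-path* is a sequence of $(N,\eta)$-moves in these directions.

Given $f$ and $\mathbf w$, use indeterminates $T$ as coefficients of the generators at each step. This gives a *universal path* $F_0=f,F_1,\dots,F_\ell$ in $Y(B[T])$, which specializes to every path from $f$ with word $\mathbf w$.

Call $f\in Y(B)$ *liftable* if $f=\Phi(b)$ for some $\Phi\in Y(k[x_1,\dots,x_s])$ and $b\in B^s$. Universal paths show that moves preserve liftability.

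**Definition.** Let $y,z$ be $s$-tuples of variables. An element $\gamma\in Y(A[y])$ is *tame over $A$* if there is a word $\mathbf w$ with the following property. For every $N$ there are $M\geq 1$ and a $(\mathbf w,N,\eta)$-path over $A[y,z,\eta]$ from $\gamma(y)$ to $\gamma(y+\eta^Mz)$.

We can always increase $M$. It will be essential that $\mathbf w$ does not depend on $N$.

**Lemma 2.1.**

*(a) Let $\gamma$ be tame over $A$ with word $\mathbf w$. Let $B$ be a domain, $0\neq c\in B$, and $A\to B_c$ a homomorphism. Suppose $b\in B_c^s$ and $\gamma(b)\in Y(B)$. For every $N$ there are $r,M$ and a $(\mathbf w,N,\eta)$-path over $B[z,\eta]$ from $\gamma(b)$ to $\gamma(b+c^r\eta^Mz)$.*

*(b) Let $A$ be a domain and $(c_1,\dots,c_l)=A$. If $\gamma\in Y(A[y])$ is tame over each $A_{c_i}$, it is tame over $A$.*

*Proof.* (a) Specialize the given path to $B_c[z,\eta]$. Its $j$th row of coefficients is $\eta^N\sum_\chi\chi(f_{j-1})p_{j\chi}$, where $\chi$ runs over products of $N$ generators. Substitute $c^e\eta$ for $\eta$, where $c^e$ clears the denominators of all $p_{j\chi}$. By induction on $j$, every step becomes an $(N,\eta)$-move over $B[z,\eta]$.

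(b) Part (a) gives paths over $A[y,z,\eta]$ from $\gamma(y)$ to $\gamma(y+c_i^r\eta^Mz)$, with common $r,M$. Write $\sum a_ic_i^r=1$. In the $i$th path substitute $y+\sum_{j<i}a_jc_j^r\eta^Mz$ for $y$ and $a_iz$ for $z$. Then concatenate. ∎

Call a finite set $S\subset k^n$ *large* if any $n$ of its elements are independent and $|S|>(n-1)\#Z$, where $\#Z$ counts simplices. Such a set spans $k^n$. Over any extension field, it is not covered by $\#Z$ proper subspaces.

**Lemma 2.2.** *Let $S$ be large and $w\neq 0$. There is a word $\mathbf u$ in $S$ with the following property. For every $N$ there is $N'$ such that, over any ring and for any $\eta$, the endpoints of any $(N',\eta)$-move in direction $w$ are joined by a $(\mathbf u,N,\eta)$-path.*

*Proof.* The assertion holds for elements of $S$ and is preserved by scaling. So it suffices to prove it for $w=w_1+w_2$, assuming it for two independent vectors $w_1,w_2$. Put $U=\langle w_1,w_2\rangle$, and let $F$ be the matrix of indeterminates.

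Consider data $(u,h,\psi,\chi)$, where $u\in S$, $h\in k^m$ is a row, and $\psi,\chi$ are generators of $J_{w,u}$ and $J_U$. We claim that the elements
$$\psi(F)\,\chi(F+uh)$$
generate an ideal of $k[F]$ whose radical contains $J_w(F)$.

At a prime where $w$ is transverse, choose $u\in S$ outside all the spans $\langle F_\tau,w\rangle$. Then some $\psi(F)$ is nonzero there. If $w_1\notin\langle F_\tau,w\rangle$, then $(F+uh)_\tau$ is independent modulo $U$ for $h=0$. Otherwise $w_1=\sum_{x\in\tau}\alpha_xF_x+\beta w$ with $\alpha\ne0$, and independence holds whenever $\sum\alpha_xh_x\ne0$. So a generic $h$ works for all $\tau$. This proves the claim. Fix finitely many data that suffice.

Let $D$ bound the degrees of the $\chi$, and choose distinct $\lambda_0,\dots,\lambda_D\in k$. For each datum put $\rho=(\eta\psi(F))^N$. By Vandermonde's determinant,
$$\rho^D\chi(F+uh)\in\big(\chi(F+\lambda_j\rho uh):0\le j\le D\big).$$
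Let $\nu$ index the pairs (datum, $j$), and put $F_\nu=F+\lambda_j\rho uh$. The index set is independent of $N$. The radical of $(\chi_\nu(F_\nu))_\nu$ contains $\eta J_w(F)$. Hence for each $L$ there is $N'$ with
$$(\eta J_w(F))^{N'}\subset\sum_\nu\big(\eta\chi_\nu(F_\nu)\big)^L\quad\text{in }k[F,\eta].$$

Given an $(N',\eta)$-move $f\mapsto f+wa$, write $a=\sum a_\nu$ accordingly. To add $wa_\nu$ to any matrix congruent to $f$ modulo $w$, add in turn
$$\lambda_j\rho uh,\qquad w_1a_\nu,\qquad w_2a_\nu,\qquad-\lambda_j\rho uh.$$
The outer two steps are $(N,\eta)$-moves, because $\psi$ is invariant modulo $\langle w,u\rangle$. The inner two are $(L,\eta)$-moves, because $\chi$ is invariant modulo $U$. Take $L$ large and apply the hypothesis on $w_1,w_2$. ∎

**Lemma 2.3.** *Free moves over $A[y]$ preserve tameness.*

*Proof.* Let $\gamma$ be tame with word $\mathbf w_0$, let $J_w(\gamma)=A[y]$, and consider $\gamma+wa$. For large $S$ put $I_S=\prod_{u\in S}J_{w,u}$. A given prime does not contain $I_S(\gamma)$ if $S$ is generic. So there are large sets $S_1,\dots,S_r$ with $\sum_j I_{S_j}(\gamma)=A[y]$.

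Define $\mathbf w_j$ by rewriting $\mathbf w_{j-1}$ in the alphabet $S_j$ using Lemma 2.2, then inserting $w$ after every letter and once more at the end.

Given $N$, choose $N=N_r\le\dots\le N_0$ so that $(\mathbf w_{j-1},N_{j-1},\eta)$-paths rewrite as paths of $(N_j,\eta)$-moves in directions from $S_j$. Choose $M\ge N_0$ that works for $\gamma$ and $N_0$, and put $y'=y+\eta^Mz$. Write
$$a=\sum_j\alpha_j(y,\gamma(y)),$$
where the entries of $\alpha_j(y,F)$ lie in $I_{S_j}(F)^{N_j}\subset A[y,F]$ and depend only on $y$ and on $F$ modulo $w$. Let $\gamma_j$ be obtained from $\gamma$ by adding $w$ times the first $j$ summands.

Inductively, suppose $\gamma_{j-1}(y)$ and $\gamma_{j-1}(y')$ are joined by a $(\mathbf w_{j-1},N_{j-1},\eta)$-path. Rewrite it in $S_j$, and apply
$$T_y(f)=f+w\alpha_j(y,f)$$
to each of its matrices. Replace the image of a step $f\to f'=f+u\epsilon$ by
$$T_yf\ \longrightarrow\ T_yf+u\epsilon\ \longrightarrow\ T_yf'.$$

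The ideals $J_u(f)$ and $J_u(T_yf)$ are equal, since both contain $J_{w,u}(f)$ and the two matrices agree modulo that ideal. So the first arrow is an $(N_j,\eta)$-move. The second is one in direction $w$: the generators of $J_{w,u}$ agree on all these matrices, so
$$\alpha_j(y,f')-\alpha_j(y,f)\in\eta^{N_j}J_{w,u}(f)^{N_j}.$$
Finally, $T_y\gamma_{j-1}(y')\to T_{y'}\gamma_{j-1}(y')=\gamma_j(y')$ is an $(N_j,\eta)$-move because $M\ge N_j$. This completes the induction. The word $\mathbf w_r$ is independent of $N$. ∎

**Lemma 2.4.** *Let $\gamma\in Y(A[t])$ and let $\mathfrak p$ be a prime of $A$. Suppose either that $\gamma$ is independent of $t$, or that every nonzero $k$-linear combination of $1$ and the minors of $\gamma$ has unit leading coefficient. Then for some $c\notin\mathfrak p$, free moves over $A_c[t]$ join $\gamma$ to an element of $Y(k)$.*

*Proof.* For $g\in M_n(k)$ and $r\in M_{n\times m}(k)$, let $\delta_j$ consist of rows $1,\dots,j-1$ of $r$ and rows $j+1,\dots,n$ of $g\gamma$.

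Work over an algebraic closure $\kappa$ of the residue field at $\mathfrak p$. For each $t_0\in\kappa$, the linear map $(g,r)\mapsto\delta_j(t_0)_\tau$ is surjective. The matrices of deficient rank in its target have codimension $n-|\tau|\ge2$. So for generic $(g,r)$ over $k$, the matrix $g$ is invertible and all $\delta_j(t_0)_\tau$ have full rank for all $t_0\in\kappa$.

The maximal minors of $(\delta_j)_\tau$ then generate the unit ideal of $A_c[t]$ for some $c\notin\mathfrak p$. This is clear if $\gamma$ is constant. In the other case, these minors are $k$-linear combinations of $1$ and minors of $\gamma$, so one of them has unit leading coefficient. The quotient by them is therefore a finite $A$-module, and Nakayama's lemma applies.

Now replace the rows of $g\gamma$ by those of $r$, one at a time. After multiplication by $g^{-1}$, the $j$th replacement is a free move in direction $g^{-1}e_j$. ∎

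**Proposition 2.5.** *Every $\Phi\in Y(k[x_1,\dots,x_s])$ is tame over $k$. Consequently, every liftable element of $Y(A[y])$ is tame over $A$.*

*Proof.* Let $D$ bound the degrees of the minors of $\Phi$, and put $e_i=2(D+1)^i$. Over $A=k[x,z]$ consider
$$\gamma(t)=\Phi(x_1+tz_1+t^{e_1},\dots,x_s+tz_s+t^{e_s}).$$
Distinct monomials of degree at most $D$ become monic polynomials in $t$ of distinct degrees. So Lemmas 2.4, 2.3 and 2.1(b) show that $\gamma$ is tame.

Specializing gives $(\mathbf w,N,\eta)$-paths, with $\mathbf w$ independent of $N$, from $\Phi(x)$ to $\Phi(x+\eta^Mz+(\eta^{Me_i})_i)$. The substitution $(x,z)\mapsto(x+\eta^Mz,0)$ gives a path from $\Phi(x+\eta^Mz)$ to the same endpoint. Thus $\Phi$ is tame.

The last assertion follows because $b(y+\eta^Mz)\equiv b(y)\pmod{\eta^M}$ for polynomials $b$. ∎

**Proposition 2.6.** *If $R$ is a smooth domain, every $f\in Y(R[t])$ is joined to $f(0)$ by moves.*

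*Proof.* It suffices to show that $f$ is liftable over $O[t]$ for every $O=R_{\mathfrak p}$. Liftability then holds over some $R_c[t]$ with $c\notin\mathfrak p$. So $f$ is tame by Proposition 2.5 and Lemma 2.1(b), and we set $\eta=1$, $z=-t$.

By Lemma 2.4 over the fraction field, $f=\Phi(b)$ with $b\in O_h[t]^s$ for some $h\ne0$. We may assume $h$ is a nonunit. Choose $S$ and $h'$ by (F4), and rename $h'$ as $h$.

By Lemma 2.1(a), there is $r$ such that moves over $O[t]$ join $f$ to $f'=\Phi(b+h^rz)$ for every $z\in O[t]^s$. Since $O_h=S_h+h^rO$, we can arrange that $b+h^rz\in S_h[t]^s$. By faithful flatness, $O\cap S_h=S$ and $f'\in Y(S[t])$.

Apply Lemma 2.4 to $f'(0)$ and lift the moves to $S[t]$. We may then assume $f'(0)\in Y(k)$. Choose $c\in k[x]\setminus\mathfrak q$ with $f'\in Y(k[x]_c[t])$. For large $e$, the matrix $\Psi=f'(c^et)$ has entries in $k[x,t]$ and is congruent to $f'(0)$ modulo $c$. Hence $\Psi\in Y(k[x,t])$, and $f'=\Psi(x,t/c^e)$ is liftable. ∎

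## 3. The complex of frames

Call a ring *good* if it is a polynomial $k$-algebra $P$ on any set of variables, or has the form
$$\tilde P=P\times_RR[t]=P\oplus tR[t],$$
where $P\to R$ is a surjection onto a smooth domain and $R[t]\to R$ is evaluation at $0$.

**Lemma 3.1.** *Let $B$ be good. Then every element of $Y(B)$ is liftable, every frame extends to a basis, $B^\times=k^\times$, and $SL_n(B)=E_n(B)$ for $n\ge3$.*

*Proof.* By (F1), only $B=\tilde P$ needs proof. Lift the moves of Proposition 2.6 along $\tilde P\to R[t]$. They carry any element of $Y(\tilde P)$ into $Y(P)$, which proves liftability.

Taking $Z$ to be a point and using (F1), every unimodular vector of length at least 3 extends to a basis. For length at most 2 this is automatic. Frames then extend by induction.

The assertion about units holds because $R$ is reduced. Finally, (F2) gives $SL_n(\tilde P)=E_n(\tilde P)SL_n(P)$, and (F1) applies. ∎

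Let $W_n(B)$ be the simplicial complex of frames in $B^n$.

**Theorem 3.2.** *If $B$ is good, the link of every frame $\sigma$ in $W_n(B)$ is $(n-|\sigma|-3)$-acyclic. In particular, $W_n(B)$ is $(n-3)$-acyclic.*

We use a standard form of Quillen's poset fibre argument.

**Lemma 3.3.** *Suppose the link of every simplex $\sigma$ of $K$, including $\emptyset$, is $(d-|\sigma|)$-acyclic. Then the following are $d$-acyclic:*

* *the complex obtained by replacing each vertex by a nonempty set of copies, with all lifts of simplices as simplices;*
* *the semisimplicial set of ordered simplices of $K$.*

*Proof.* The preimage $K_\sigma$ of a closed simplex $\sigma$ is $(|\sigma|-2)$-acyclic. It is a join of nonempty sets in the first case, and the complex of injective words in the second (Farmer's theorem). Up to quasi-isomorphism, the cone of the projection to $K$ is filtered with quotients that are sums of $\tilde C_*(K_\sigma)\otimes\tilde C_*(\operatorname{Lk}\sigma)[2]$, for $\sigma\ne\emptyset$. These have no homology below degree $d+2$. ∎

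We prove Theorem 3.2 by induction on $n$, for all good rings at once. It is trivial for $n\le2$. For $\sigma\ne\emptyset$, the link is obtained from $W_{n-|\sigma|}(B)$ by replacing each vector of $B^n/\langle\sigma\rangle$ by its lifts. Lemma 3.3 therefore handles all nonempty $\sigma$. We use this to show that sufficiently divisible moves preserve homology classes.

**Lemma 3.4.** *Let $B$ be a finitely generated polynomial ring. Let $\zeta$ be a reduced $q$-cycle of $Z$, where $\dim Z=q\le n-3$. Let $f\in Y(B)$ and $J=J_w(f)$. There is $N$ such that, for every $B$-algebra $B'$, the class*
$$\alpha(a)=[(f+wa)_*\zeta]\in\tilde H_q(W_n(B'))$$
*equals $\alpha(0)$ whenever $a$ has entries in $J^NB'$.*

*Proof.* Assume $J\ne0$. All exponents and elements of $B$ chosen below are independent of $B'$.

Write oriented chains as exterior products of vertices. The part of $\zeta$ on simplices containing $\sigma$ is $[\sigma]\wedge\zeta_\sigma$, where $\zeta_\sigma$ is a reduced cycle in the link of $\sigma$. For $a$ with entries in $JB'$, let $\beta_\sigma(a)$ be the class of the cycle
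$$\bigwedge_{x\in\sigma}\big([f_x+a_xw]-[f_x]\big)\wedge f_*\zeta_\sigma. \tag{1}$$
It depends only on the $a_x$ with $x\in\sigma$, and it vanishes if one of them is zero. Moreover
$$\alpha=\sum_\sigma\beta_\sigma,\qquad\beta_\emptyset=\alpha(0).$$

We show by descending induction that, for $\sigma\ne\emptyset$, the function $\beta_\sigma$ vanishes on some power of $J$. Suppose all $\beta_\tau$ with $\tau\supsetneq\sigma$ vanish on $J^eB'$, where $e\ge1$.

*Step 1: additivity.* Fix $x\in\sigma$, and fix $a_y\in J^eB'$ for the other $y\in\sigma$. Regard $\beta_\sigma$ as a function $\beta(a_x)$. We claim that its zeros in $J^{e+1}B'$ are closed under addition.

Let $b,b'\in J^{e+1}B'$. Cramer's rule gives a linear form $\lambda$ with coefficients in $J^eB'$ such that
$$\lambda(w)=0,\qquad\lambda(f_x)=b,\qquad\lambda(f_y)=0\quad(y\in\sigma\setminus x).$$
The automorphism $g=1+w\lambda$ satisfies $g_*\alpha(\,\cdot\,)=\alpha(\,\cdot+\lambda f)$.

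Take the iterated finite difference of this identity at $0$, with increment $b'$ in coordinate $x$ and $a_y$ in each other coordinate $y\in\sigma$. This kills $\beta_\tau$ unless $\tau\supset\sigma$. For $\tau\supsetneq\sigma$, the function $\beta_\tau$ vanishes at all the arguments that occur. What remains is
$$g_*\beta(b')=\beta(b+b')-\beta(b),$$
which proves the claim.

*Step 2: local vanishing.* Let $\mathcal P$ be a finite set of primes of $B$ not containing $J$. We find $c\in J^{e+1}$ outside these primes such that $\beta_\sigma$ vanishes on $cB'$.

The cycle $f_*\zeta_\sigma$ lies in $L=f(\operatorname{Lk}_Z\sigma)$ and has degree $q-|\sigma|$. By the known acyclicity of links, it bounds in a finite complex $D$ with $L\subset D\subset\operatorname{Lk}f_\sigma$ and $\dim D\le q-|\sigma|+1$.

Subdivide $D$ barycentrically relative to $L$, labelling each barycentre by the sum of the vectors of its simplex. Now $L$ is a full subcomplex, and the labels $v_x$ make $(f_\sigma,v_\rho)$ a frame for every simplex $\rho$.

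Treat the vertices $x\notin L$ one at a time. For $\rho\ni x$ and each prime in $\mathcal P$, the spans
$$\langle f_\sigma,v_\rho\rangle\qquad\text{and}\qquad\langle f_\sigma,v_{\rho\setminus x},w\rangle$$
have dimension at most $q+2<n$. Choose $u\in k^n$ outside all of them. By prime avoidance, choose $c_0$ outside the primes of $\mathcal P$ and in all the ideals of maximal minors of $(f_\sigma,v_\rho,u)$, $\rho\ni x$. Replace $v_x$ by $v_x+\mu c_0u$ with $\mu\in k$ generic. This preserves the frame conditions and puts $v_x$ outside all spans of the second kind.

At the end, every $(f_\sigma,v_\rho,w)$ is independent at the primes of $\mathcal P$. Indeed, this holds for the simplex $\rho\cap L$, and we can add the other vertices in the order in which they were treated.

Choose $c\in J^{e+1}$ outside these primes and in all the ideals of maximal minors of $(f_\sigma,v_\rho,w)$. Adding multiples of $cw$ to vectors of $f_\sigma$ preserves all the frames $(f_\sigma,v_\rho)$. So when the $a_x$ lie in $cB'$, replacing $f_*\zeta_\sigma$ in (1) by its filling gives a chain whose boundary is $\pm(1)$.

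*Step 3: globalization.* Order the vertices of $\sigma$. We prove the following by induction on $j$. For every $\mathcal P$ as above, there are $N>e$ and $c\in J^{e+1}$ outside its primes such that $\beta_\sigma$ vanishes when its first $j$ arguments lie in $J^NB'$ and the others lie in $cB'$.

The case $j=0$ is Step 2. For the inductive step, apply the case $j$ to $\mathcal P\cup\{\mathfrak p\}$ for every $\mathfrak p\not\supset J$. Finitely many of the resulting elements $c_i$ generate an ideal containing a power $J^N$. Increase $N$ beyond their associated exponents and put $c=\prod c_i$. Write argument $j+1$ as a sum of multiples of the $c_i$ and apply Step 1.

The case $j=|\sigma|$ completes the proof. ∎

*End of the proof of Theorem 3.2.* Let $\zeta$ be a reduced $q$-cycle of $W_n(B)$, with $0\le q\le n-3$. Let $Z$ be its support and $f\in Y(B)$ the inclusion. By liftability it suffices to show that $f_*\zeta$ bounds for any $f\in Y(B)$ with $B=k[x_1,\dots,x_s]$.

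By Proposition 2.5 there is one word $\mathbf w$ such that, for every $N$, a $(\mathbf w,N,1)$-path joins $f$ to $f(0)$. Let $F_0,\dots,F_\ell$ be the universal path over $B[T]$. Choose $N$ satisfying Lemma 3.4 for all pairs $(F_{j-1},w_j)$.

The path for this $N$ is a specialization of the universal path, so each of its steps preserves the homology class. Finally, $f(0)_*\zeta$ is coned off by a generic vector of $k^n$. ∎

## 4. Homological stability

Call a group action *unipotent* if the module has a finite filtration with trivial quotients. A unipotent module with zero coinvariants is zero.

**Proposition 4.1.** *For good $B$ and $n\ge3$, we have $H_q(SL(B),SL_n(B))=0$ for $q\le n-1$.*

*Proof.* We run the argument of Nesterenko–Suslin with coefficients in $\Lambda=\mathbb Z[k^\times/k^{\times n}]$, on which matrices act by the determinant. Put $h_q(j)=H_q(GL_j(B);\Lambda)$.

The stabilizer of the last $p$ basis vectors is $GL_{j-p}(B)\ltimes V$, where $V$ is a $k$-vector space. We first show that its homology with coefficients in $\Lambda$ is $h_*(j-p)$. The scalar matrix $a^{-n}$ acts trivially on $\Lambda$ and by $a^n$ on $V$.

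Let $\mathbb F$ be a prime field and $b>0$. By the Künneth formula, $H_b(-;\mathbb F)$ is a polynomial functor of degree at most $b$ on abelian groups. So the action of $a^n$ on $H_b(V;\mathbb F)$ is a polynomial function of $a$ of degree at most $nb$, vanishing at $0$. Choose $a_1,\dots,a_r\in k$, with $r>nb$, whose nonempty partial sums $a_I$ are all nonzero. The central element
$$\sum_{I\ne\emptyset}(-1)^{|I|+1}[a_I^{-n}]$$
of the group ring has augmentation 1 and annihilates $H_b(V;\mathbb F)\otimes\Lambda$. Hence $GL_{j-p}(B)$ has no homology with these coefficients. The Hochschild–Serre spectral sequence and universal coefficients give the assertion.

Let $C_p(j)$ be free abelian on the ordered frames of size $p\ge0$ in $B^j$. By Theorem 3.2 and Lemma 3.3, this complex is exact for $p\le j-2$. We obtain a spectral sequence
$$E^1_{p,q}(j)=h_q(j-p),$$
whose abutment vanishes for $p+q\le j-2$. The differential from column 1 to column 0 is stabilization.

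With $e=e_{j-1}$ and $e'=e_j$, the formula
$$\sigma\mapsto(\sigma,e,e')-(\sigma,e,e+e')+(\sigma,e',e+e')$$
defines a $GL_{j-2}(B)$-equivariant chain map $C_*(j-2)\to C_{*+2}(j)$. On $E^1$ it is multiplication by the unit $1-1+\langle-1\rangle$ of $\Lambda$.

It follows that $d^1$ vanishes on column 2, and that $E^2_{p,q}(j-2)\cong E^2_{p+2,q}(j)$ for $p\ge0$. By induction on $j$, we get $E^2=E^\infty$. Hence $h_q(j-1)\to h_q(j)$ is surjective for $q\le j-2$ and injective for $q\le j-3$.

Put $\Gamma_j=\det^{-1}(k^{\times n})\subset GL_j(B)$. By Shapiro's lemma, $H_q(\Gamma_\infty,\Gamma_n)=0$ for $q\le n-1$. The quotient $k^{\times n}$ acts trivially on $H_*(SL_n(B))$, since it is represented by scalars. It also acts trivially on $H_*(SL(B))$. So it acts unipotently on the relative homology. Apply Hochschild–Serre to the lowest nonzero relative group. ∎

## 5. Proof of Theorem A

For a general smooth ring the complex of frames need not be highly acyclic. We therefore use simplicial resolutions, in the spirit of Gersten, Swan and Keune.

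Let $P_\bullet(A)\to A$ be the standard functorial free simplicial resolution of a $k$-algebra, with kernel $I_\bullet$. Write $SL_n(I)$ for a congruence subgroup, and put
$$V_n(A)=|BSL_n(I_\bullet)|,\qquad X_n(A)=|BSL_n(P_\bullet(A))|.$$
For $3\le n\le\infty$, (F1) gives a fibration sequence
$$V_n(A)\to X_n(A)\to BE_n(A),$$
whose monodromy is conjugation. The ideal $I_\bullet$ is contractible. So adjoining to $SL_j(I_\bullet)$ an off-diagonal block with entries in $I_\bullet$ is a weak equivalence.

**Lemma 5.1.** *Let $I$ be a contractible ideal in a simplicial ring $Q$, and put $V_j=|BSL_j(I)|$. Then $E_n(Q_0)$ acts trivially on the image of $H_*(V_{n-1})\to H_*(V_n)$. In particular, $E(Q_0)$ acts trivially on $H_*(V_\infty)$.*

*Proof.* The stabilizer of $e_n$ in $SL_n(I)$ projects to $SL_{n-1}(I)$ by a weak equivalence. Elementary matrices in the last row normalize this stabilizer and do not affect the projection, so they act trivially on its homology. By transposition, elementary matrices in the last column also fix the image. Together these matrices generate $E_n(Q_0)$. ∎

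The next proposition is an analogue of Suslin's stability theorem for Volodin spaces.

**Proposition 5.2.** *For good $B$, we have $H_i(V_\infty(B),V_n(B))=0$ for $i\le n-3$.*

*Proof.* We use induction on $n$ and omit $B$ from the notation. The spaces are connected, so assume $n\ge4$. Put $G=SL_n(I_\bullet)$.

For an ordered frame $\sigma$ in $B^n$ of size $p\le n-2$, let $T_\sigma$ be the homotopy orbit space of $G$ acting on the simplicial set of frames over $P_\bullet(B)$ that lift $\sigma$. It is nonempty, and $T_\emptyset=V_n$. Let $\mathcal R_\sigma$ be the cone of $C_*(T_\sigma)\to C_*(V_\infty)$.

Suppose $1\le p\le n-3$. Then $SL_{n-p}(B)=E_{n-p}(B)$, so the stabilizer of $\sigma$ in $SL_n(B)$ lifts to the stabilizer of a lifted frame. Hence $G$ is transitive on lifts, and $T_\sigma\simeq V_{n-p}$. By induction,
$$H_i(\mathcal R_\sigma)=0\quad\text{for }i\le n-p-3. \tag{2}$$
For $p=n-2$ we have $H_0(\mathcal R_\sigma)=0$.

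Use the face maps to form the total complex
$$\mathcal R=\bigoplus_{1\le|\sigma|\le n-2}\mathcal R_\sigma[|\sigma|-1].$$
The ordered frames of size at most $n-2$ form an $(n-4)$-acyclic space, both over $B$ and over each $P_r(B)$. Therefore
$$H_i(\mathcal R)\to H_i(\mathcal R_\emptyset)=H_i(V_\infty,V_n)$$
is onto for $i\le n-3$. By (2), both groups vanish for $i<n-3$. It remains to show that $M=H_{n-3}(V_\infty,V_n)$ vanishes.

*The action of $SL_n(B)$ on $M$ is unipotent.* For $|\tau|\le n-3$, let $\mathcal R^\tau\subset\mathcal R$ be the subcomplex indexed by the nonempty faces of $\tau$. Filter these complexes by $|\sigma|$. All their $E^1$ terms vanish below total degree $n-3$, and in that degree the terms for the $\mathcal R^\tau$ generate those for $\mathcal R$. So the groups $H_{n-3}(\mathcal R^\tau)$ generate $H_{n-3}(\mathcal R)$.

After translation, $\tau=(e_1,\dots,e_p)$. Let $H\subset G$ be the stabilizer of the linear form $\phi=e_1^*+\dots+e_p^*$. For $\emptyset\ne\sigma\subset\tau$, let $G_\sigma$ be the stabilizer of the standard lift, so that $T_\sigma\simeq BG_\sigma$.

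Choose a complement to $\langle\sigma\rangle$ inside $\ker\phi$. This exhibits both $G_\sigma$ and $H\cap G_\sigma$ as $SL_{n-|\sigma|}(I_\bullet)$ with an off-diagonal block adjoined. So the inclusions $H\cap G_\sigma\subset G_\sigma$ are weak equivalences, and they are compatible with faces. Thus $H_{n-3}(\mathcal R^\tau)\to M$ factors through $H_{n-3}(V_\infty,BH)$.

The group $H$ is conjugate to $SL_{n-1}(I_\bullet)$ with a block adjoined. Hence $M$ is generated by translates of the image of $H_{n-3}(V_\infty,V_{n-1})$. By Lemma 5.1, the image of $M\to H_{n-4}(V_n)$ has trivial action. So does the kernel, which is a quotient of $H_{n-3}(V_\infty)$.

*The coinvariants of $M$ vanish.* Let $X'$ be the homotopy pullback of $X_\infty$ to $BSL_n(B)$. Proposition 4.1 and Lemma 5.1 give $H_i(X_\infty,X')=0$ for $i\le n-1$. Proposition 4.1 applied to each $P_r(B)$ gives $H_i(X_\infty,X_n)=0$ in the same range. Therefore
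$$H_0(SL_n(B);M)=H_{n-3}(X',X_n)=0.$$
It follows that $M=0$. ∎

Now let $R$ be a smooth domain, and let $P_\bullet=P_\bullet(R)$ with kernel $I_\bullet$. The rings $\tilde P_r=P_r\times_RR[t]$ are good. They form a resolution of $R[t]$ with the same kernel $I_\bullet$. Put $\tilde X_n=|BSL_n(\tilde P_\bullet)|$.

The fibration $V_n(R)\to\tilde X_n\to BE_n(R[t])$ restricts to $X_n(R)$ over $BE_n(R)$. Its monodromy factors through $t\mapsto0$, because $I_\bullet\cdot tR[t]=0$. We obtain a spectral sequence
$$E^2_{a,b}=H_a\big(E_n(R[t]),E_n(R);H_b(V_n(R))\big)\Longrightarrow H_{a+b}(\tilde X_n,X_n(R)). \tag{3}$$

For $n=\infty$, its $E^2$ term vanishes by Lemma 5.1 and (F3). Applying (F3) also to the $P_r$, we find that
$$BSL(k)\to X_\infty(R)\to\tilde X_\infty\quad\text{are homology isomorphisms.} \tag{4}$$
By Proposition 4.1, $X_n(R)$ and $\tilde X_n$ have their stable homology in degrees at most $n-2$. Hence
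$$H_q(\tilde X_n,X_n(R))=0\qquad(q\le n-2). \tag{5}$$

**Lemma 5.3.** *$E_n(R)$ acts trivially on $H_b(V_n(R))$ for $b\le n-4$.*

*Proof.* Let $Q$ be the diagonal of $P_\bullet(\tilde P_\bullet)$. The maps $Q\to\tilde P_\bullet\to R[t]$ are surjective weak equivalences. Put
$$F_n=|BSL_n(\ker(Q\to\tilde P_\bullet))|=|r\mapsto V_n(\tilde P_r)|,\qquad V'=|BSL_n(\ker(Q\to R[t]))|.$$

In the fibration $F_\infty\to|BSL(Q)|\to\tilde X_\infty$, the projection is a homology isomorphism by (F3) and (4). The monodromy is trivial on homology by Lemma 5.1. So $F_\infty$ is acyclic. By Proposition 5.2, $F_n$ is $(n-4)$-acyclic.

The fibration $F_n\to V'\to V_n(R)$ now gives $H_b(V')\cong H_b(V_n(R))$ for $b\le n-4$. This isomorphism is equivariant for $g(t)\mapsto g(0)$. So every $g\in E_n(R[t])$ with $g(0)=1$ acts trivially on $H_b(V')$.

On the other hand, evaluation at $t=1$ gives maps $\tilde P_r\to R$, and hence a map $Q\to P_\bullet$. The induced map $V'\to V_n(R)$ is equivariant for $g(t)\mapsto g(1)$.

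This map is onto in homology. Indeed, freeness of $P_\bullet$ lets us lift $R\subset R[t]$ to a map $P_\bullet\to Q$. The composite $P_\bullet\to Q\to P_\bullet$ is simplicially homotopic to the identity over $R$, by the comparison theorem for free resolutions.

Every element of $E_n(R)$ equals $g(1)$ for some $g\in E_n(R[t])$ with $g(0)=1$. The lemma follows. ∎

*Proof of Theorem A.* Suppose $q\le n-2$ is minimal with $H_q(E_n(R[t]),E_n(R))\ne0$. This group is $E^2_{q,0}$ in (3), and its differentials land in $E^r_{q-r,r-1}$.

If $q-r=0$, the target vanishes, because relative $H_0$ vanishes for any coefficients. If $q-r\ge1$, then $r-1\le n-4$. The coefficients are then trivial by Lemma 5.3, and the target vanishes by minimality of $q$. So $E^2_{q,0}$ survives, contradicting (5).

Thus $H_q(E_n(R))\to H_q(E_n(R[t]))$ is onto for $q\le n-2$. It is split injective by evaluation at $0$.

A general smooth algebra is a finite product of smooth domains, so the Künneth formula applies. Finally, (F1) and (F2) identify the groups $G_n(R)/E_n(R)$ and $G_n(R[t])/E_n(R[t])$. The relative Hochschild–Serre spectral sequence gives the cases $SL_n$ and $GL_n$. ∎

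## 6. Proof of Theorem B

Like Bux–Mohammadi–Wortman, we use a group of units acting on an apartment of a building. We obtain independent homology classes by conjugating it along an $s$-adic eigenvector.

**A universal torus.** Work first over $\mathbb Z[s,t]$. Put $b_i=(-1)^i$ for $1\le i\le n$, except that for even $n$ we put
$$b_2=1+s,\qquad b_4=1-s+s^2-s^3+s^4.$$
Set
$$c_i=b_i+s^{4+i}t,\qquad\delta=\prod_i(-1)^i,\qquad p(x)=\prod_i(x+c_i)-\delta.$$
Then $p(0)\equiv0\pmod{s^5}$. In $\mathbb Z[t][[s]]$, the element $p'(0)$ is a unit if $n$ is odd, and is $s^2$ times a unit if $n$ is even. By Hensel's lemma, $p$ has a root $\xi\in\mathbb Z[t][[s]]$.

Let $v(x)=(1,x,\dots,x^{n-1})^T$, and let $M$ be the companion matrix with $Mv(x)\equiv xv(x)\pmod{p(x)}$. Since $\prod(M+c_i)=\delta$, the matrices $(M+c_i)^2$ with $i<n$ generate an abelian subgroup $\Theta\subset SL_n(\mathbb Z[s,t])$. Its elements are polynomials in $M$.

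Choose $\xi_N\in\mathbb Z[s,t]$ congruent to $\xi$ modulo $s^N$. Let $g_N$ have columns $v(\xi_N),s^Ne_2,\dots,s^Ne_n$. Their span is $M$-stable, so by (F1)
$$g_N^{-1}\Theta g_N\subset SL_n(\mathbb Z[s,t])=E_n(\mathbb Z[s,t]). \tag{6}$$

**Specialization.** A Noetherian local domain that is not a field is dominated by a discrete valuation ring. So $R$ embeds in a complete discrete valuation ring $O$, and we can specialize $s$ to an element of $R$ with $0<|s|<1$. Let $K$ be the fraction field of $O$, and put $\Gamma=SL_n(O[t])$.

The elements $s^{4+i}$ are distinct. Hensel's lemma in $K((1/t))$ therefore gives $n$ roots $x_j=-s^{4+j}t+(\text{lower terms})$ of $p$. They satisfy
$$\deg(x_j+c_i)=1\quad(i\ne j),\qquad\deg(x_j+c_j)=1-n. \tag{7}$$

The polynomial $p$ is irreducible over $K(t)$. Indeed, a nonconstant monic factor in $K[t][x]$ omitting the root $x_i$ would take a value of positive degree at $-c_i$. That value would have to divide $p(-c_i)=-\delta$.

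**Cycles.** Let $\mathcal B$ be the Bruhat–Tits building of $SL_n(K((1/t)))$, a contractible complex of dimension $n-1$. Each chamber has a unique description as a chain of $K[[1/t]]$-lattices
$$L_0\subset L_1\subset\dots\subset L_n=tL_0,$$
where a basis of $L_i$ has determinant of degree $i$. This orders the vertices of every chamber, invariantly under $GL_n(K[t])$.

Passing from equivariant chains to coinvariant chains gives a homomorphism
$$\pi:H_{n-1}(\Gamma)\to H_{n-1}(C_*(\mathcal B)_\Gamma)\subset\mathbb Z[\Gamma\backslash\text{chambers}].$$
It kills the image of $H_{n-1}(G_n(R))$, since $G_n(R)$ fixes a vertex.

By (7), $\Theta\cong\mathbb Z^{n-1}$ acts cocompactly by translations on the apartment $\mathcal A$ of the basis $(v(x_j))_j$. Orient $\mathcal A$, and let $\varepsilon(\Delta)=\pm1$ compare this orientation with the vertex order of a chamber $\Delta$. The fundamental class of the group (6) gives a class in $H_{n-1}(E_n(R[t]))$ whose image under $\pi$ is
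$$z_N=\sum_{\Delta\in\Theta\backslash\mathcal A}\varepsilon(\Delta)\,[\Gamma g_N^{-1}\Delta].$$
We show that the $z_N$ span a group of infinite rank.

Use the Gauss norm on $K[t]$ and on its completion, which contains $\xi$. Put $v=v(\xi)$ and $\mathcal E_N=g_NM_n(O[t])g_N^{-1}$. Every $\gamma\in\mathcal E_N$ preserves the completed span of the columns of $g_N$. Hence
$$\gamma v=\lambda v+s^Nu,\qquad|\lambda|,|u|\le1. \tag{8}$$
For chambers $\Delta=(L_i)$ and $\Delta'=(L'_i)$, put
$$\mathcal H_d(\Delta,\Delta')=\{\gamma\in M_n(K[t]):\gamma L_i\subset t^dL'_i\text{ for all }i\}.$$
This is a finite-dimensional space over the complete field $K$, so all norms on it are equivalent.

**Claim 1.** *Let $\Delta,\Delta'\subset\mathcal A$. If $g_N^{-1}\Delta$ and $g_N^{-1}\Delta'$ are $\Gamma$-equivalent for infinitely many $N$, then $\varepsilon(\Delta)=\varepsilon(\Delta')$.*

For those $N$ there are $\gamma_N\in\mathcal H_0(\Delta,\Delta')\cap\mathcal E_N$ of determinant 1. By (8), $v\wedge\gamma_Nv\to0$, whereas $\gamma_N\not\to0$. So the linear map $\gamma\mapsto v\wedge\gamma v$ kills some nonzero $\gamma\in\mathcal H_0(\Delta,\Delta')$.

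Let $\ell(x)$ be the first entry of $\gamma v(x)$. Irreducibility of $p$ gives $\gamma v(x_j)=\ell(x_j)v(x_j)$ for all $j$. Since $\ell\ne0$ and $\deg_x\ell<n$, all these eigenvalues are nonzero.

Thus $\det\gamma$ is a nonzero polynomial. It has degree at most 0 because $\gamma L_0\subset L'_0$. Hence $\gamma L_i=L'_i$ for all $i$. So $\gamma$ is a translation of $\mathcal A$ that carries $\Delta$ to $\Delta'$ and preserves the vertex order. This proves the claim.

**Claim 2.** *For fixed chambers $\Delta,\Delta'$, we have $g_N^{-1}\Delta\in\Gamma\Delta'$ for only finitely many $N$.*

Suppose not. Choose $d$ so that the matrix units $e_{12},e_{21}$ lie in $\mathcal H_d(\Delta',\Delta')$. Conjugating them gives, for infinitely many $N$,
$$\nu_N,\nu'_N\in\mathcal H_d(\Delta,\Delta)\cap\mathcal E_N,\qquad\nu_N^2=0,\qquad\operatorname{tr}(\nu_N\nu'_N)=1.$$
By irreducibility of $p$, the function $\gamma\mapsto|\gamma v|$ is a norm on $\mathcal H_d(\Delta,\Delta)$. So both sequences are bounded, by (8).

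Write $\nu_Nv=\lambda_Nv+s^Nu_N$ as in (8). Then
$$0=\nu_N^2v=\lambda_N^2v+s^N(\lambda_Nu_N+\nu_Nu_N).$$
Hence $\lambda_N\to0$, and so $\nu_N\to0$. This contradicts $\operatorname{tr}(\nu_N\nu'_N)=1$ and proves the claim.

By Claim 1, $z_N\ne0$ for large $N$. By Claim 2, each basis element occurs in only finitely many $z_N$. So the $z_N$ span a group of infinite rank.

The cokernel in Theorem B therefore surjects onto a subgroup of infinite rank of a free abelian group. That subgroup is free, so the surjection splits. ∎

**Remark.** Knudson also conjectured that his classes $t^{l_1}\wedge\dots\wedge t^{l_i}\in H_i(SL_2(\mathbb Z[t]))$ have infinite order. This has a short proof.

Let $SL_2(\mathbb Z[t])$ act on the tree of Nagao's amalgam $SL_2(\mathbb Q)*_{B(\mathbb Q)}B(\mathbb Q[t])$. The vertex belonging to the second factor has stabilizer $B(\mathbb Z)\times t\mathbb Z[t]$, and every edge at that vertex has stabilizer $B(\mathbb Z)$. By Bass–Serre theory, the projection to $t\mathbb Z[t]$ extends to the whole group: send the other vertex groups and the stable letters to zero. So $t\mathbb Z[t]$ is a retract of $SL_2(\mathbb Z[t])$, and $\bigwedge^i t\mathbb Z[t]$ is a direct summand of $H_i(SL_2(\mathbb Z[t]))$.
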